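\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\theoremstyle{plain}
\newtheorem{definition}[remark]{Definition}
\newtheorem{theorem}[remark]{Theorem}
\newtheorem{proposition}[remark]{Proposition}
\newtheorem{corollary}[remark]{Corollary}
\newtheorem{lemma}[remark]{Lemma}
\renewcommand{\labelenumi}{\roman{enumi})}
\DeclareMathOperator{\Id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\halpha}{\widehat{\alpha}}
\newcommand{\hbeta}{\widehat{\beta}}
\newcommand{\hM}{\widehat{M}}

\title{Haar weights and quantum groupoid duality for conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

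\begin{document}
\maketitle

\begin{abstract}
We associate to every strongly additive conformal net a measured quantum
groupoid that is dual to its own opposite, and obtain its Haar weights
from the positivity of the energy. The Drinfeld center of its
corepresentation category is the category of superselection sectors of
the net. In particular, quantum groupoid duality applies to loop groups
at every level, and yields modular categories that are not the center
of any finite quantum groupoid.
\end{abstract}

\section{Introduction}

The duality theory of Baaj and Skandalis \cite{bs} has been carried over
to quantum groupoids in two settings. For $C^*$-algebras, Timmermann
\cite{ti} introduced $C^*$-pseudo-Kac systems and proved a duality
theorem for their coactions, with locally compact groupoids as the
guiding example. For von Neumann algebras, Lesieur \cite{le} and Enock
\cite{en} developed measured quantum groupoids, which come with
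Pontryagin duality and with Takesaki duality for actions. The reach of
this theory depends on where Haar weights can be found. The standard
examples, listed in \cite[Section 2]{en2}, are built from groupoids,
from quantum groups, or from inclusions that are assumed to carry
suitable operator-valued weights \cite{ev}. Two classes of objects seem
to lie outside. Infinite-dimensional groups, such as loop groups, have
no Haar measure. The modular categories of chiral conformal field theory
were one motivation for finite quantum groupoids \cite{bsz}, but their
Witt classes \cite{dmno} usually prevent them from arising from a finite
quantum groupoid by the quantum double construction.

We show that both classes are reached when the base is a factor of type
III. Let $\A$ be a strongly additive conformal net, for instance the net
of a loop group at some level, and put $N=\A[0,1]$ and $M=\A[-1,1]$. We
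prove the following.
\begin{enumerate}
\item With a coproduct that cuts an interval into its two halves, $M$ is
  a measured quantum groupoid $\G(\A)$ over $N$ (Theorem \ref{thm:mqg}).
\item The Pontryagin dual of $\G(\A)$ is its opposite (Theorem
  \ref{thm:dual}), and each local algebra is a crossed product of a
  smaller one by $\G(\A)$ (Corollary \ref{cor:duality}).
\item The corepresentations of $\G(\A)$ are the solitons of $\A$, and the
  Drinfeld center of their category is the braided category of sectors
  of $\A$ (Theorems \ref{thm:corep} and \ref{thm:center}).
\end{enumerate}
We assume neither rationality nor finite index.

The analytic core is Theorem \ref{thm:local}. It says that local algebras
admit partial traces: there is an operator-valued weight that removes the
left part of an interval, and it stays semifinite when the interval is
shortened on the right. This locality is exactly the invariance of the
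Haar weight. To prove it, we smear a Connes cocycle of the vacuum state,
which gives integrable elements that are not localized, and then localize
them by a sequence of diffeomorphisms of bounded energy.

Several ingredients are due to others. The coproduct is a form of the
vacuum axiom of Bartels, Douglas and Henriques \cite{bdh}. For nets of
finite index, Henriques \cite{he1,he2} proved that the Drinfeld center of
the category of solitons is the category of sectors. Section 5 adapts his
use of absorbing objects, and does not need the index assumption. The
relation between modular groups and translations is the one behind
Wiesbrock's half-sided modular inclusions \cite{wi}, and diffeomorphisms
like those of Lemma \ref{lem:diffeo} are used by Fewster and Hollands
\cite{fh} to show that their energy inequality is sharp. To our knowledge,
the Haar weights and the quantum groupoid $\G(\A)$ are new.

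Our results concern the von Neumann algebraic setting. We verify the Kac
relation of \cite{ti} up to a scalar, but we neither compute this scalar
nor construct a regular $C^*$-algebraic model of $\G(\A)$.

\paragraph{Organization}
Section 2 collects what we need about conformal nets and measured quantum
groupoids.

Section 3 constructs operator-valued weights between local algebras and
proves their locality.

Section 4 assembles the measured quantum groupoid and computes its dual.

Section 5 determines its corepresentations and their Drinfeld center.

Section 6 specializes to loop groups.

\paragraph{Preliminaries}
Hilbert spaces are separable, and representations of von Neumann algebras
are normal and unital. Any two nonzero representations of a factor of
type III are therefore equivalent. We write ``nsf'' for ``normal,
semifinite and faithful''. For an operator-valued weight $T$, we denote by
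$\mathfrak{N}_T$ the left ideal of all $x$ such that $T(x^*x)$ is bounded.

Let $C\subseteq B$ be von Neumann algebras. We use four facts from
modular theory.
\begin{itemize}
\item[(W1)] Let $\nu$ be an nsf weight on $C$. For every nsf
  operator-valued weight $T$ from $B$ to $C$, the modular group of
  $\nu\circ T$ restricts to $\sigma^\nu$ on $C$, and to a group
  $\sigma^T$ on $C'\cap B$ that does not depend on $\nu$. Conversely, an
  nsf weight on $B$ whose modular group restricts to $\sigma^\nu$ has the
  form $\nu\circ T$ \cite{ha}.
\item[(W2)] If $\varphi$ is an nsf weight on $B$ and $(c_t)$ is a strongly
  continuous unitary $\sigma^\varphi$-cocycle, then
  $\Ad(c_t)\circ\sigma^\varphi_t$ is the modular group of an nsf weight
  \cite[Theorem VIII.3.8]{ta}.
\item[(W3)] A pair $(a,b)$ belongs to the graph of $\sigma^\varphi_{-i}$ if
  and only if $\mathfrak{N}_\varphi a^*\subseteq\mathfrak{N}_\varphi$,
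  $\mathfrak{N}_\varphi b\subseteq\mathfrak{N}_\varphi$ and
  $\varphi(ax)=\varphi(xb)$ for all
  $x\in\mathfrak{N}_\varphi^*\mathfrak{N}_\varphi$. If $\gamma$ is a
  continuous one-parameter automorphism group of $C$ and
  $\gamma_{-i}\subseteq\sigma^\varphi_{-i}$, then
  $\gamma_t=\sigma^\varphi_t|_C$ for all $t$
  \cite[Part I, Sections 3 and 4]{ha}.
\item[(W4)] Let $\omega$ be the state of a cyclic and separating unit vector
  $\Omega$ for $B$, let $\Phi$ be an nsf weight on $B$, and put
  $u_t=[D\omega:D\Phi]_t$. If $x\in B$ and
  $t\mapsto\sigma^\Phi_t(x)u_t^*$ extends to an entire function $F$, then
  $\Phi(xx^*)=\|F(-i/2)\Omega\|^2$ \cite[3.15]{st}.
\end{itemize}

We denote the relative tensor product over a von Neumann algebra $N$ by
$\boxtimes$. If $X$ is an $N$-bimodule and $\lambda,\sigma$ are
endomorphisms of $N$, we write ${}_\lambda X$ and $X_\sigma$ for $X$ with
the left action composed with $\lambda$, or the right action composed
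with $\sigma$. We always identify
\begin{equation}\label{eq:unit}
{}_\lambda L^2(N)\boxtimes X={}_\lambda X,\qquad
X\boxtimes L^2(N)_\sigma=X_\sigma .
\end{equation}
In the first case, $n\boxtimes1$ becomes the original left action of
$n\in N$ on $X$, and $1\boxtimes y$ becomes $y$ for every left module map
$y$. The second case is symmetric.

\section{Conformal nets and measured quantum groupoids}

\paragraph{Conformal nets}
We identify $S^1$ with $\R\cup\{\infty\}$. Intervals are closed and proper
and have nonempty interior, and $I'$ is the closure of the complement of
$I$.

A \emph{conformal net} consists of von Neumann algebras $\A(I)$ on a Hilbert
space $H\neq\mathbb{C}$ and a strongly continuous projective unitary
representation $\U$ of the orientation-preserving diffeomorphisms of $S^1$,
subject to the following axioms. The algebra $\A(I)$ increases with $I$
and commutes with $\A(I')$. We have $\U(g)\A(I)\U(g)^*=\A(gI)$, and
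$\U(g)$ commutes with $\A(I)$ if $g|_I=\Id$. On the M\"obius group, $\U$ is
a unitary representation of positive energy. Its invariant vectors are
the multiples of a unit vector $\Omega$, which is cyclic for the net.

Throughout, we assume that $\A$ is \emph{strongly additive}: if an interval
$I$ is the union of two intervals $I_1,I_2$ that meet in one point, then
$\A(I)=\A(I_1)\vee\A(I_2)$. The following facts are standard.
\begin{itemize}
\item[(N1)] Each $\A(I)$ is a factor of type III, has $\Omega$ as a cyclic
  and separating vector, and is generated by the algebras of the
  intervals in the interior of $I$. Haag duality $\A(I)'=\A(I')$ holds
  \cite{bgl,gf}. Hence $\U(g)\in\A(I)$ if $g$ is supported in $I$, and
  for $I=I_1\cup I_2$ as above,
  \begin{equation}\label{eq:relcomm}
  \A(I)\cap\A(I_2)'=\A(I_1).
  \end{equation}
\item[(N2)] Every smooth embedding $f\colon I\to S^1$ induces a map
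  $\A(f)\colon\A(I)\to\A(fI)$, compatibly with composition and
  restriction \cite[Section 4]{bdh}. If $f$ preserves the orientation,
  $\A(f)$ is the isomorphism $\Ad\U(g)$ for any extension $g$ of $f$.
  Otherwise, it is an anti-isomorphism. The modular unitaries of
  $(\A[p,\infty],\Omega)$ are those of the M\"obius maps
  $z\mapsto p+e^{-2\pi t}(z-p)$. If $J_I$ is the modular conjugation of
  $(\A(I),\Omega)$ and $j_I$ is the M\"obius reflection that fixes the
  endpoints of $I$, then $J_Ix^*J_I=\A(j_I)(x)$ for $x\in\A(I)$
  \cite{bgl,gf}.
\item[(N3)] The translation $z\mapsto z+s$ is implemented by $e^{isP}$, where
  $P\geq0$ and $P\Omega=0$. If $c$ is the central charge and $\phi$ is a
  compactly supported diffeomorphism of $\R$, then
  \[
  \big\|P^{1/2}\U(\phi)^*\Omega\big\|^2
  =\frac{c}{48\pi}\int_\R\Big(\frac{\phi''}{\phi'}\Big)^2dz .
  \]
  This is the integrated transformation law of the stress-energy tensor
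  \cite{cw,fh}.
\end{itemize}

\paragraph{Measured quantum groupoids}
We follow \cite[Section 3]{en}; a summary is given in \cite{en2}. Let $N$
and $M$ be von Neumann algebras, and let $\alpha,\beta\colon N\to M$ be an
embedding and an anti-embedding with commuting ranges. Every $M$-module
is an $N$-bimodule, with left action $\alpha$ and right action $\beta$. If
$K$ and $L$ are faithful $M$-modules, the \emph{fiber product} $M*_NM$ is the
commutant of $M'\boxtimes1$ and $1\boxtimes M'$ on $K\boxtimes L$. It does
not depend on $K$ and $L$, up to a canonical isomorphism.

A \emph{Hopf bimodule} structure is a normal embedding
$\Gamma\colon M\to M*_NM$ such that
$(\Gamma*\Id)\Gamma=(\Id*\Gamma)\Gamma$ and
\begin{equation}\label{eq:gamma}
\Gamma(\alpha(n))=\alpha(n)\boxtimes1,\qquad
\Gamma(\beta(n))=1\boxtimes\beta(n)\qquad(n\in N).
\end{equation}
It turns $K\boxtimes L$ into an $M$-module. The \emph{opposite} Hopf bimodule
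has base $N^{op}$, with $\alpha$ and $\beta$ interchanged and $\Gamma$
flipped.

Let $T$ be an nsf operator-valued weight from $M$ to $\alpha(N)$. Embed the
right $N$-module $K$ into $\ell^2\otimes L^2(N)$. Then $M*_NM$ lies in a
corner of $\mathcal{L}(\ell^2)\mathbin{\overline\otimes}M$, and the
\emph{slice map} $\Id*T$ is the restriction of $\Id\otimes T$. It is
independent of the choices made. One calls $T$ \emph{left-invariant} if
$(\Id*T)\Gamma(x)=T(x)\boxtimes1$ whenever $x\ge0$ and $T(x)$ is bounded.
Right invariance of an nsf operator-valued weight $T'$ from $M$ to
$\beta(N)$ is defined symmetrically.

\begin{definition}
A \emph{measured quantum groupoid} is a Hopf bimodule
$(N,M,\alpha,\beta,\Gamma)$ with a left-invariant $T$, a right-invariant
$T'$ and an nsf weight $\nu$ on $N$ such that the modular groups of
$\Phi=\nu\circ\alpha^{-1}\circ T$ and $\Psi=\nu\circ\beta^{-1}\circ T'$
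commute.
\end{definition}

Given these data, represent $M$ on $L^2(M)$, with modular conjugation $J$,
and put $\hbeta(n)=J\alpha(n)^*J$ and $\halpha(n)=J\beta(n)^*J$. There is a
\emph{dual} measured quantum groupoid with Hopf bimodule
$(N,\hM,\alpha,\hbeta,\widehat\Gamma)$, where $\hM$ acts on $L^2(M)$ and
commutes with $\beta(N)$ and $\halpha(N)$. There is also a
pseudo-multiplicative unitary
\[
W\colon L^2(M)\mathbin{{}_\beta\boxtimes_\alpha}L^2(M)\to
L^2(M)\mathbin{{}_\alpha\boxtimes_{\hbeta}}L^2(M),
\]
where the subscripts name the actions that are fused. It intertwines the
remaining six actions of $N$ as follows, the index denoting the leg:
\begin{equation}\label{eq:W}
\alpha_1\mapsto\alpha_2,\quad\halpha_1\mapsto\halpha_1,\quad
\halpha_2\mapsto\halpha_2,\quad\beta_2\mapsto\beta_2,\quad
\hbeta_1\mapsto\hbeta_1,\quad\hbeta_2\mapsto\beta_1 .
\end{equation}

\section{Local operator-valued weights}

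\paragraph{Weights with a geometric modular group}
Fix an even smooth function $\chi$ that equals $1$ near $0$ and is
supported in $(-\frac14,\frac14)$. For $p\in\mathbb{Z}$, consider the vector
field
\[
\xi_p(z):=-2\pi(z-p)\chi(z-p)\,\partial_z
\]
on $\R$. These fields have disjoint supports and vanish at all integers.

\begin{lemma}\label{lem:flow}
Let $p<q$ be integers, and let $\xi$ be a smooth vector field on $[p,q]$
that equals $\xi_p$ near $p$ and $-\xi_q$ near $q$. Then
$t\mapsto\A(\exp t\xi)$ is the modular group of an nsf weight on $\A[p,q]$.
\end{lemma}
\begin{proof}
Choose a diffeomorphism $f\colon[p,q]\to[0,\infty]$ that equals $z-p$ near
$p$ and $1/(q-z)$ near $q$. Near $0$ and $\infty$, the field $f_*\xi$ equals
$-2\pi z\partial_z$. We extend it by $-2\pi z\partial_z$ to a smooth field
$\eta$ on $S^1$, and lift $\U(\exp t\eta)$ to a strongly continuous unitary
group $V_t$. Let $\Delta$ be the modular operator of
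$(\A[0,\infty],\Omega)$. By (N2), $c_t:=V_t\Delta^{-it}$ implements a
diffeomorphism supported in $[0,\infty]$, so $c_t\in\A[0,\infty]$.
Moreover, $c_{s+t}=c_s\Delta^{is}c_t\Delta^{-is}$. By (W2), $\Ad V_t$ is the
modular group of an nsf weight on $\A[0,\infty]$. Pull this weight back
along $\A(f)$.
\end{proof}

\begin{proposition}\label{prop:exist}
There is an nsf operator-valued weight $\widetilde T$ from $\A[-1,2]$ to
$\A[0,2]$ such that $\sigma^{\widetilde T}$ is induced by the flow of
$\xi_{-1}+\xi_0$ on $[-1,0]$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:flow} to $\xi_{-1}+\xi_0-\xi_2$ on $[-1,2]$ and to
$\xi_0-\xi_2$ on $[0,2]$. The first flow restricts to the second, so (W1)
applies. The relative commutant is $\A[-1,0]$ by \eqref{eq:relcomm}.
\end{proof}

\paragraph{The locality theorem}
The restriction of a semifinite operator-valued weight to a subalgebra can
be infinite on all nonzero positive elements. The following result excludes
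this for the subalgebras that matter here.

\begin{theorem}\label{thm:local}
Let $p_1<p_2<p_3<p_4$, and let $T$ be an nsf operator-valued weight from
$\A[p_1,p_4]$ to $\A[p_2,p_4]$. Then $T$ restricts to an nsf
operator-valued weight $T_0$ from $\A[p_1,p_3]$ to $\A[p_2,p_3]$, and
$\sigma^{T_0}=\sigma^T$ on $\A[p_1,p_2]$.
\end{theorem}

The proof uses diffeomorphisms that slow down the translations to the right
of the point $1$, at a bounded cost in energy.

\begin{lemma}\label{lem:diffeo}
There are numbers $\ve_k\to0$ and diffeomorphisms $\phi_k$ of $\R$, $k\ge3$,
each supported in a compact subset of $(0,\infty)$, such that
$\sup_k\int(\phi_k''/\phi_k')^2dz<\infty$ and
\begin{equation}\label{eq:slow}
\phi_k\big(\phi_k^{-1}(z)+s\big)=z+\ve_ks
\quad\text{for all }z\in[1,k],\ |s|\le k .
\end{equation}
\end{lemma}
\begin{proof}
Choose a smooth nonincreasing function $h$ on $\R$ such that $h=0$ on
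$(-\infty,\frac14]$, $h(z)+2\log z$ is a negative constant for $z\geq1$, and
$\int_0^\infty e^h\,dz<\frac12$. Then $\int(h')^2dz<\infty$. Let $h_k$ be
smooth and nonincreasing, equal to $h$ on $(-\infty,k]$, constant on
$[k+1,\infty)$, and such that $|h_k'|\le|h'|$. Put
\[
\psi_k(z):=\int_0^ze^{h_k},\qquad \ve_k:=e^{h_k(k+1)}\le k^{-2}.
\]
Then $\psi_k''/\psi_k'=h_k'$, and $\psi_k$ is affine with slope $\ve_k$ on
$[k+1,\infty)$. Since $\psi_k(2k+1)\le\frac12+(k+1)k^{-2}<1$, the map
$\psi_k$ satisfies \eqref{eq:slow}. This remains true if we change $\psi_k$
to the right of $\psi_k^{-1}(k)+k$.

We make two such changes. First, we let $\log\psi_k'$ increase from
$\log\ve_k$ to $0$ over an interval of length $L$. This adds
$O((\log\ve_k)^2/L)$ to the integral. Beyond some point $z_0$, the new map
is $z\mapsto z-m$ with $m\geq0$. Second, we replace it there by
$z-m\,\theta((z-z_0)/L')$, where $\theta$ is a fixed smooth function that
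decreases from $1$ to $0$ within $(0,1)$. This adds $O(m^2/L'^3)$. Take $L$
and then $L'$ so large that each contribution is at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By (N2), we may move the four points to $-1,0,1,\infty$. Put
\[
B:=\A[-1,\infty],\quad C:=\A[0,\infty],\quad
B_0:=\A[-1,1],\quad C_0:=\A[0,1].
\]
If $x\in B_0$ is positive, then $vT(x)v^*=T(vxv^*)=T(x)$ for all unitaries
$v\in\A[1,\infty]$. By \eqref{eq:relcomm}, $T(x)$ belongs to the extended
positive part of $C_0$. So the restriction $T_0$ is a faithful normal
operator-valued weight from $B_0$ to $C_0$. We have to prove that it is
semifinite and to compute its modular group.

\emph{Step 1: a cocycle.} Let $\omega$ and $\nu$ be the states of $\Omega$ on
$B$ and $C$. Put $\Phi:=\nu\circ T$ and $u_t:=[D\omega:D\Phi]_t\in B$. By
(W1) and (N2), we have for all $n\in C$
\begin{equation}\label{eq:transl}
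u_tnu_t^*=\sigma^\omega_t\big(\sigma^\nu_{-t}(n)\big)
=e^{is(t)P}ne^{-is(t)P},\qquad\text{where } s(t):=e^{-2\pi t}-1 .
\end{equation}
Hence $u_t=e^{is(t)P}w_t$ with unitaries $w_t\in C'$. These depend strongly
continuously on $t$, and $w_0=1$.

\emph{Step 2: integrable elements.} Let $g$ be a centered Gaussian
probability density, and put
\[
y:=\int g(t)u_t\,dt,\qquad \kappa_g:=\int|g(t+i/2)|\,dt .
\]
We claim that $T(y^*y)\le\kappa_g^2$. Let $n\in C$ be entire for
$\sigma^\nu$. The cocycle identity $u_{t+r}=u_t\sigma^\Phi_t(u_r)$ gives
\[
\sigma^\Phi_t(n^*y^*)u_t^*=\sigma^\nu_t(n^*)\int g(r-t)u_r^*\,dr,
\]
and this extends to an entire function of $t$. Put
$m:=\sigma^\nu_{-i/2}(n^*)\in C$, so that $\|m\Omega\|=\|n\Omega\|$. By
\eqref{eq:transl} and the relation $P\Omega=0$,
\[
\|mu_r^*\Omega\|=\|u_rmu_r^*\Omega\|=\|m\Omega\|=\|n\Omega\| .
\]
Now (W4) yields
\[
\nu\big(n^*T(y^*y)n\big)=\Phi(n^*y^*yn)
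=\Big\|\int g(r+i/2)\,mu_r^*\Omega\,dr\Big\|^2\le\kappa_g^2\|n\Omega\|^2 .
\]
The vectors $n\Omega$ are dense in $H$, and $T(y^*y)$ is a lower
semicontinuous quadratic form on $H$. The claim follows.

\emph{Step 3: localization.} Take $\phi_k$ from Lemma \ref{lem:diffeo}, and
choose unitaries $v_k\in C$ that represent $\U(\phi_k)$. Put
\[
u_{k,t}:=v_ku_tv_k^*=v_ke^{is(t)P}v_k^*\,w_t,\qquad
y_k:=v_kyv_k^*=\int g(t)u_{k,t}\,dt .
\]
Since $T$ is $C$-bimodular, each $y_k$ lies in the set
\[
\{x\in B\mid\|x\|\le1,\ T(x^*x)\le\kappa_g^2\}.
\]
This set is convex. It is strongly closed, because normal weights are lower
semicontinuous, and therefore it is weakly compact. Let $x_g$ be a weak
cluster point of $(y_k)$. Then $x_g\in\mathfrak{N}_T$ and $\|x_g\|\le1$.

Let $m\in\A(I)$ for some interval $I\subset(1,\infty)$, and fix $t$. The
unitary $w_t$ commutes with $m$. By \eqref{eq:slow} and (N2), we have for
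all large $k$
\[
u_{k,t}\,m\,u_{k,t}^*=e^{i\ve_ks(t)P}me^{-i\ve_ks(t)P},
\]
and this tends $*$-strongly to $m$. Hence
$u_{k,t}m-mu_{k,t}=(u_{k,t}mu_{k,t}^*-m)u_{k,t}$ tends weakly to $0$. By
dominated convergence, so does $y_km-my_k$. Thus $x_g$ commutes with
$\A[1,\infty]$, and $x_g\in B_0$ by \eqref{eq:relcomm}.

\emph{Step 4: semifiniteness.} By (N3) and Lemma \ref{lem:diffeo}, the number
$E:=\sup_k\|P^{1/2}v_k^*\Omega\|^2$ is finite. Since $P\geq0$ and
$|e^{i\theta}-1|\le|\theta|$, we get
\begin{align*}
|\langle\Omega|u_{k,t}\Omega\rangle-1|
&\le\|w_t\Omega-\Omega\|
+\big|\big\langle v_k^*\Omega\,\big|\,(e^{is(t)P}-1)v_k^*\Omega\big\rangle\big|\\
&\le\|w_t\Omega-\Omega\|+E|s(t)| .
\end{align*}
The left-hand side is also at most $2$. The last bound does not depend on
$k$ and tends to $0$ as $t\to0$. Therefore,
$\langle\Omega|x_g\Omega\rangle\to1$ as the variance of $g$ tends to $0$.
The $x_g$ are contractions, so $x_g\Omega\to\Omega$. Since $\Omega$ is cyclic
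for $B'$, it follows that $x_g\to1$ strongly. Hence the left ideal
$\mathfrak{N}_{T_0}=\mathfrak{N}_T\cap B_0$ is weakly dense in $B_0$, that
is, $T_0$ is semifinite.

\emph{Step 5: the modular group.} The restriction of $\Phi$ to $B_0$ is the
nsf weight $\Phi_0=(\nu|_{C_0})\circ T_0$. Let $(a,b)$ lie in the graph of
$\sigma^T_{-i}$, so that $a,b\in\A[-1,0]\subseteq B_0$. The conditions in
(W3) hold for $\Phi$ and pass to $\Phi_0$. Thus
$\sigma^T_{-i}\subseteq\sigma^{\Phi_0}_{-i}$, and the second part of (W3)
gives $\sigma^T=\sigma^{T_0}$ on $\A[-1,0]$.
\end{proof}

\section{The measured quantum groupoid of a conformal net}

\paragraph{The data}
From now on, we put
\[
N:=\A[0,1],\qquad M:=\A[-1,1],\qquad R:=\A(z\mapsto-z)\colon M\to M .
\]
Let $\alpha\colon N\to M$ be the inclusion and $\beta:=R\circ\alpha$. Let
$\hbeta$ and $\halpha$ be the maps on $N$ induced by $z\mapsto2-z$ and
$z\mapsto2+z$. By strong additivity, $M=\alpha(N)\vee\beta(N)$.

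For $\ell\in\{2,4\}$, the covering $\R\to S^1$, $z\mapsto\tan(\pi z/\ell)$,
induces a faithful representation $\pi_\ell$ of $\A(I)$ on $H$ for each
interval $I\subset\R$ of length less than $\ell$. Haag duality holds for
these representations on the circle $\R/\ell\mathbb{Z}$. By (N2), we can
identify $L^2(N)$ with $H$, where the left action is $\pi_2$ and the right
action is $\pi_2\circ\beta=\pi_2\circ\hbeta$. Whenever we treat $H$ as an
$N$-bimodule, we mean this one.

Let $0<\ve<1$, and let $r\colon[-1,1]\to[-1,\ve]$ be a diffeomorphism that is
the identity on a neighborhood of $[-1,0]$. Then $\rho:=\A(r)$ is an
endomorphism of $M$ that fixes $\beta(N)$ pointwise and maps $N$ into
itself. The bimodules ${}_\rho H$ and $H_\rho$ are $M$-modules via
$\pi_2\circ\rho$ and $\pi_2\circ R\rho R$, respectively. The commutants of
$M$ on these modules are
\begin{equation}\label{eq:comm}
\pi_2(\A[\ve,1])\quad\text{and}\quad\pi_2(\A[1,2-\ve]).
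\end{equation}

\paragraph{The coproduct}
\begin{proposition}\label{prop:hopf}
There is a unique normal $*$-homomorphism $\Gamma\colon M\to M*_NM$ that
satisfies \eqref{eq:gamma}. It is an isomorphism, and
$(N,M,\alpha,\beta,\Gamma)$ is a Hopf bimodule. For every faithful
$M$-module $L$, the map $\Gamma$ is given by $\rho$ on
${}_\rho H\boxtimes L=L$ and by $R\rho R$ on $L\boxtimes H_\rho=L$.
\end{proposition}
\begin{proof}
Uniqueness holds because $\alpha(N)$ and $\beta(N)$ generate $M$. We compute
the fiber product on ${}_\rho H\boxtimes L=L$. By \eqref{eq:comm} and
\eqref{eq:relcomm}, it is
\[
M\cap\A[\ve,1]'=\A[-1,\ve]=\rho(M).
\]
On this space, $\alpha(n)\boxtimes1=\rho(\alpha(n))$ and
$1\boxtimes\beta(n)=\beta(n)=\rho(\beta(n))$. So $\Gamma:=\rho$ satisfies
\eqref{eq:gamma}. The normal maps $(\Gamma*\Id)\Gamma$ and
$(\Id*\Gamma)\Gamma$ agree on $\alpha(N)$ and $\beta(N)$, and hence on $M$.
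Finally, $R\rho R$ satisfies \eqref{eq:gamma} on $L\boxtimes H_\rho$, so it
equals $\Gamma$ there.
\end{proof}

\paragraph{The Haar weights}
Let $T$ be the restriction to $M$ of the operator-valued weight
$\widetilde T$ from Proposition \ref{prop:exist}, and put $T':=RTR$. By Lemma
\ref{lem:flow}, we can choose an nsf weight $\nu$ on $N$ whose modular group
is induced by the flow of $\xi_0-\xi_1$.

\begin{theorem}\label{thm:mqg}
$\G(\A):=(N,M,\alpha,\beta,\Gamma,T,T',\nu)$ is a measured quantum groupoid.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:local}, $T$ is an nsf operator-valued weight from $M$ to
$\alpha(N)$. Hence $T'$ is one from $M$ to $\beta(N)$.

To check left invariance, we represent the first factor of the fiber
product on ${}_\rho H$. As a right $N$-module, this is $L^2(N)$. So $\Id*T$
becomes $T$, the map $\Gamma$ becomes $\rho$, and $T(x)\boxtimes1$ becomes
$\rho(T(x))$. We must therefore show that
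\begin{equation}\label{eq:inv}
T\circ\rho=\rho\circ T .
\end{equation}
Extend $r$ to a diffeomorphism $g$ of $\R$ that is supported in $(0,2)$.
Then $\rho$ is implemented by $\U(g)\in\A[0,2]$, and \eqref{eq:inv} follows
from the $\A[0,2]$-bimodularity of $\widetilde T$. In the same way, if we
represent the second factor on $H_\rho$, right invariance of $T'$ reads
$T'\circ R\rho R=R\rho R\circ T'$. This is \eqref{eq:inv} conjugated by $R$.

It remains to compare the modular groups. By (W1), Proposition
\ref{prop:exist} and Theorem \ref{thm:local}, the group $\sigma^\Phi$ is
induced by the flow of $\xi_0-\xi_1$ on $[0,1]$ and by the flow of
$\xi_{-1}+\xi_0$ on $[-1,0]$. By strong additivity,
\[
\sigma^\Phi_t=\A\big(\exp t(\xi_{-1}+\xi_0-\xi_1)\big).
\]
We have $\Psi=\Phi\circ R$, and the reflection $z\mapsto-z$ carries $\xi_p$
to $\xi_{-p}$. Hence
\[
\sigma^\Psi_t=R\sigma^\Phi_{-t}R=\A\big(\exp t(\xi_{-1}-\xi_0-\xi_1)\big).
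\]
The fields $\xi_p$ have disjoint supports, so the two groups commute.
\end{proof}

\paragraph{Duality}
We identify $L^2(M)$ with $H$ by means of $\pi_4$. By (N2), the modular
conjugation acts as the reflection $z\mapsto2-z$ of $\R/4\mathbb{Z}$. So the
maps $\hbeta$ and $\halpha$ of Section 2 are the ones defined above,
composed with $\pi_4$. The four actions $\alpha,\hbeta,\halpha,\beta$ thus
belong to the four quarters of the circle. The rotation by half a turn is
implemented by a symmetry $U$, which interchanges $\alpha$ with $\halpha$
and $\beta$ with $\hbeta$.

\begin{theorem}\label{thm:dual}
\begin{enumerate}
\item We have $\hM=\pi_4(\A[0,2])$. The translation $z\mapsto z+1$ induces an
  isomorphism from the opposite of the Hopf bimodule of $\G(\A)$ onto the
  dual Hopf bimodule.
\item The unitary $W$ is determined by \eqref{eq:W} up to a scalar. If
  $\Sigma$ denotes the flip, then $(\Sigma(1\boxtimes U)W)^3$ is a scalar.
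\end{enumerate}
\end{theorem}
\begin{proof}
i) The algebra $\hM$ contains $\alpha(N)\vee\hbeta(N)=\pi_4(\A[0,2])$ and
commutes with $\halpha(N)\vee\beta(N)=\pi_4(\A[2,4])$. Haag duality gives
equality. Let $\kappa$ be the anti-automorphism of $N$ induced by
$z\mapsto1-z$. The translation maps $M$ onto $\hM$, and carries $\beta$ to
$\alpha\circ\kappa$ and $\alpha$ to $\hbeta\circ\kappa$. It intertwines the
flipped coproduct with $\widehat\Gamma$, since both are determined by their
values on the two copies of the base.

ii) Suppose that an operator on the source space of $W$ commutes with all
six actions. The actions $\halpha_i$ and $\hbeta_i$ generate $M'$ on the leg
$i$, so the operator lies in $M*_NM=\Gamma(M)$. This factor is generated by
$\alpha_1$ and $\beta_2$, so the operator is a scalar. This proves the first
assertion. By \eqref{eq:W}, the unitary $\Sigma(1\boxtimes U)W$ permutes the
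six actions in the two cycles
\[
\alpha_1\mapsto\halpha_1\mapsto\halpha_2\mapsto\alpha_1,\qquad
\beta_2\mapsto\hbeta_1\mapsto\hbeta_2\mapsto\beta_2 .
\]
So its cube commutes with all of them.
\end{proof}

\begin{remark}
Part ii) is the Kac relation of \cite{bs,ti}, up to a scalar, and it has a
geometric meaning here. The source of $W$ consists of two squares glued
into a hexagon, and $\Sigma(1\boxtimes U)W$ rotates this hexagon by a third
of a turn.
\end{remark}

Recall from \cite[Sections 6 and 9]{en} that an action of $\G(\A)$ on a von
Neumann algebra $D$ consists of an anti-embedding $b\colon N\to D$ and a
coassociative embedding $D\to D*_NM$ that maps $b(n)$ to
$1\boxtimes\beta(n)$. The crossed product is generated by the image of $D$
and by $1\boxtimes\hM'$, and it carries a dual action.

\begin{corollary}\label{cor:duality}
\begin{enumerate}
\item For every action of $\G(\A)$ on a von Neumann algebra $D$, the crossed
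  product by the dual action is isomorphic to $D$.
\item For the trivial action on $D=N^{op}$, the inclusion
  $D\subseteq D\rtimes\G(\A)$ is isomorphic to $\A[-1,0]\subseteq\A[-2,0]$.
\end{enumerate}
\end{corollary}
\begin{proof}
i) By Theorem \ref{thm:mqg} and Enock's biduality theorem \cite[11.6]{en},
the double crossed product is $D*_N\mathcal{L}(L^2(M))$, that is, the
commutant of $D'\boxtimes1$. Since $N$ is a factor of type III, $L^2(M)$ is
isomorphic to $L^2(N)$ as a left $N$-module. By \eqref{eq:unit}, this
commutant is isomorphic to $D$.

ii) The inclusion is $\beta(N)\subseteq\beta(N)\vee\hM'=\hM'$. Now apply
Theorem \ref{thm:dual} i).
\end{proof}

\section{Corepresentations and the Drinfeld center}

\paragraph{Corepresentations}
Let $\mathcal{C}$ be a full subcategory of the category of $N$-bimodules that
is closed under $\boxtimes$. A \emph{half-braiding} of a bimodule $X$ with
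$\mathcal{C}$ is a natural family of unitary bimodule maps
$e_Y\colon Y\boxtimes X\to X\boxtimes Y$, $Y\in\mathcal{C}$, such that
\begin{equation}\label{eq:hex}
e_{Y_1\boxtimes Y_2}=(e_{Y_1}\boxtimes1)(1\boxtimes e_{Y_2}).
\end{equation}
The $M$-modules form such a subcategory, because $M=\alpha(N)\vee\beta(N)$.

\begin{definition}
A \emph{corepresentation} of $\G(\A)$ is an $N$-bimodule together with a
half-braiding with the category of $M$-modules. A morphism is a bimodule
map that commutes with the half-braidings. The tensor product is
$\boxtimes$, with the composite half-braiding.
\end{definition}

This is a reformulation of \cite[5.1]{en}. By naturality, the half-braiding
amounts to one unitary $e_{L^2(M)}$ that intertwines the actions of $M'$. Up
to a flip, this is the unitary $V$ considered there, and \eqref{eq:hex} is
the relation $(\Id*\Gamma)(V)=V_{12}V_{13}$.

\paragraph{Solitons}
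Let $X$ be an $N$-bimodule. We write $\pi_X$ for the left action of
$\A[0,1]$. We also write $\pi_X$ for the representations of $\A[-1,0]$ and
$\A[1,2]$ that correspond to the right action under $\beta$ and $\hbeta$.
For example, $\pi_H=\pi_2$.

\begin{definition}
We call $X$ \emph{sewn at $0$} if $\pi_X$ extends to representations of
$\A[-1,\ve]$ and $\A[-\ve,1]$ for all $0<\ve<1$. We call $X$ \emph{sewn at $1$}
if $\pi_X$ extends to representations of $\A[0,2-\ve]$ and $\A[\ve,2]$ for
all $0<\ve<1$. We denote the corresponding full subcategories by $\cS_0$
and $\cS_1$.
\end{definition}

By strong additivity, these extensions are unique, they agree on overlaps,
and every bimodule map intertwines them. The objects of $\cS_0$ and $\cS_1$
are the \emph{solitons} of \cite{he2}: they are representations of the net on
the circle $\R/2\mathbb{Z}$ cut open at one point. By
\cite[Lemma 1.9]{bdh}, $\cS_0\cap\cS_1$ is the category $\Rep(\A)$ of locally
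normal representations, or \emph{sectors}, of $\A$. Every $M$-module belongs
to $\cS_0$.

\begin{theorem}\label{thm:corep}
An $N$-bimodule underlies a corepresentation of $\G(\A)$ if and only if it is
sewn at $1$, and the corepresentation is then unique. The forgetful functor
identifies the tensor category of corepresentations with $\cS_1$.
\end{theorem}

We first construct the half-braidings.

\begin{lemma}\label{lem:braid}
The category $\cS_0$ is closed under $\boxtimes$. Each $X\in\cS_1$ has a
half-braiding $e^X$ with $\cS_0$ that is natural in $X$.
\end{lemma}
\begin{proof}
Let $Y\in\cS_0$ be nonzero and $0<\ve<1$. Choose unitaries
$\phi,\psi\colon Y\to H$ that intertwine the actions of $\A[-1,\ve]$ and of
$\A[-\ve,1]$, respectively. We call them a \emph{left} and a \emph{right
chart}. They are bimodule isomorphisms
\[
\phi\colon Y\to{}_\lambda H,\qquad\psi\colon Y\to H_\sigma,
\]
where $\lambda,\sigma$ are endomorphisms of $N$ that fix $\A[0,\ve]$
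pointwise. Conversely, all such isomorphisms are charts. By
\eqref{eq:unit}, $\boxtimes$-products of charts are again charts. So $\cS_0$
is closed under $\boxtimes$.

The unitary $\psi\phi^*$ commutes with $\pi_2(\A[-\ve,\ve])$. By Haag duality,
$\psi\phi^*=\pi_2(w)$ for a unique $w\in\A[\ve,2-\ve]$. For $n\in N$, we have
\[
w\lambda(n)=nw\ \text{ in }\A[0,2-\ve],\qquad
w\hbeta(n)=\hbeta(\sigma(n))w\ \text{ in }\A[\ve,2],
\]
because $\pi_2$ is faithful on these two algebras. Hence $\pi_X(w)$ is a
unitary bimodule map ${}_\lambda X\to X_\sigma$. We put
\[
e^X_Y:=(1\boxtimes\psi^*)\,\pi_X(w)\,(\phi\boxtimes1).
\]
This is natural in $X$, and $e^H_Y$ is the identity of $Y$.

Let $y\colon Y\to Y'$ be a bimodule map, and choose $\phi',\psi',w'$ for $Y'$.
After decreasing $\ve$, we may use the same $\ve$ for all charts. By
\eqref{eq:relcomm}, we have $\phi'y\phi^*=\pi_2(m)$ and
$\psi'y\psi^*=\pi_2(m')$ with $m\in\A[\ve,1]$ and $m'\in\A[1,2-\ve]$. Then
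$w'm=m'w$. Under \eqref{eq:unit}, $\pi_2(m)\boxtimes1=\pi_X(m)$ and
$1\boxtimes\pi_2(m')=\pi_X(m')$. Thus $e^X_Y$ is natural in $Y$. Taking
$y=\Id$ shows that it is independent of the charts.

Finally, choose charts for $Y_1$ and $Y_2$, with associated unitaries $w_1$
and $w_2$. In the product charts, the right-hand side of \eqref{eq:hex} is
$\pi_X(w_1)\pi_X(w_2)=\pi_X(w_1w_2)$. The case $X=H$ shows that $w_1w_2$ is the
unitary associated to the product charts. This proves \eqref{eq:hex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corep}]
By Lemma \ref{lem:braid}, every $X\in\cS_1$ is a corepresentation, and all
bimodule maps between such objects are morphisms.

Conversely, let $(X,e)$ be a corepresentation. Fix $0<\ve<1$, take $r$ and
$\rho$ as in Section 4, and put $K:={}_\rho H$. Choose a diffeomorphism $g$ of
$[0,2]$ such that
\[
g=r^{-1}\ \text{ on }[0,\ve],\qquad g(z)=2-r(2-z)\ \text{ for }z\in[1,2].
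\]
Then $g[\ve,1]=[1,2-\ve]$, and $g$ is the identity near $0$ and $2$. So $g$
defines a diffeomorphism of $\R/2\mathbb{Z}$. Its implementing unitary $u$ is
an isomorphism of $M$-modules $K\to H_\rho$. Consider the unitary
\[
v:=(1\boxtimes u)e_K\colon{}_\rho X=K\boxtimes X\to X\boxtimes H_\rho=X_\rho .
\]
We claim that
\begin{equation}\label{eq:v}
v\,\pi_X(x)\,v^*=\pi_X\big(\A(g)(x)\big)
\quad\text{for all }x\in\A[0,\ve]\cup\A[\ve,1]\cup\A[1,2].
\end{equation}
For the first and the third algebra, this says that $v$ is left and right
$N$-linear. For $x\in\A[\ve,1]$, the operator $\pi_2(x)$ is an endomorphism of
the $M$-module $K$ by \eqref{eq:comm}, and \eqref{eq:v} follows from the
naturality of $e$.

By \eqref{eq:v}, the map $x\mapsto v\pi_X(\A(g)^{-1}(x))v^*$ is a
representation of $\A(g[0,1])=\A[0,2-\ve]$ that extends $\pi_X$. Likewise,
$x\mapsto v^*\pi_X(\A(g)(x))v$ is a representation of
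$\A(g^{-1}[1,2])=\A[\ve,2]$ that extends $\pi_X$. Hence $X\in\cS_1$.

The half-braiding $e^X$ also yields a unitary $v_0$ that satisfies
\eqref{eq:v}. By strong additivity, $d:=v_0^*v$ is a bimodule automorphism
of $X$, and $e_K=e^X_K(1\boxtimes d)$. All nonzero $M$-modules are isomorphic
to $K$, so the same formula holds for $K\boxtimes K$. Now \eqref{eq:hex} and
the naturality of $e^X$ in $X$ give $d^2=d$. Thus $d=1$ and $e=e^X$.

The forgetful functor respects tensor products by definition.
\end{proof}

\paragraph{The Drinfeld center}
The \emph{Drinfeld center} of $\mathcal{C}$ consists of the objects of
$\mathcal{C}$ equipped with a half-braiding with $\mathcal{C}$. For the
corepresentation category of a quantum group, it describes the quantum
double.

The category $\Rep(\A)$ has the braiding of Doplicher, Haag and Roberts; see
\cite{gf,klm}. This braiding is natural, and it is the identity for two
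endomorphisms that are localized in disjoint intervals in a prescribed
order. The two possible orders give mutually reverse braidings.

\begin{theorem}\label{thm:center}
The Drinfeld center of the category of corepresentations of $\G(\A)$ is
equivalent, as a braided tensor category, to $\Rep(\A)$ with one of these
two braidings.
\end{theorem}
\begin{proof}
We first compute the center of $\cS_0$. Let $e$ be a half-braiding of
$X\in\cS_0$ with $\cS_0$. By Theorem \ref{thm:corep}, $X\in\cS_1$, and $e=e^X$
on $M$-modules. Let $Y\in\cS_0$ and $K={}_\rho H$. Then $K\boxtimes Y={}_\rho Y$
is an $M$-module via $\pi_Y\circ\rho$. Applying \eqref{eq:hex} to
$K\boxtimes Y$, we find $1\boxtimes e_Y=1\boxtimes e^X_Y$, and hence $e=e^X$.
Together with Lemma \ref{lem:braid}, this identifies the center of $\cS_0$
with the tensor category $\cS_0\cap\cS_1=\Rep(\A)$.

Let $Y={}_\lambda H$ and $X={}_\mu H$ be sectors, where $\lambda$ is the identity
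on $\A[0,\frac12]$ and $\mu$ is the identity on $\A[\frac12,1]$. Take
$\ve=\frac12$ and $\phi=\Id$ in the proof of Lemma \ref{lem:braid}. Then
$\pi_X=\pi_2$ on $\A[\frac12,2]$, so $\pi_X(w)=\psi$ and $e^X_Y$ is the
identity operator on $H$. Thus we obtain one of the two standard braidings.

Finally, interchange the left and right actions on each bimodule by means
of the anti-automorphism $\kappa$ from Theorem \ref{thm:dual}. This is the
rotation $z\mapsto z+1$ of $\R/2\mathbb{Z}$. It reverses the order of
$\boxtimes$ and carries $\cS_1$ to $\cS_0$. Hence the center of $\cS_1$ is that
of $\cS_0$ with the reverse braiding. Theorem \ref{thm:corep} completes the
proof.
\end{proof}

\section{The measured quantum groupoid of a loop group}

\paragraph{The data}
Let $G$ be a compact, simple, simply connected Lie group, and let $k\geq1$ be
an integer. Denote by $\pi_k^G$ the projective vacuum representation of the
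loop group of $G$ at level $k$. Let $\A_{G,k}(I)$ be generated by the operators
$\pi_k^G(\gamma)$, where $\gamma$ is a smooth loop that is trivial outside $I$.
This is a strongly additive conformal net; see \cite{gf,wa,tl} and
\cite[Section 4]{bdh}.

\paragraph{The quantum groupoid}
Theorem \ref{thm:mqg} provides Haar weights on the factor $M$ generated by
the loops supported in $[-1,1]$. The coproduct undoes the concatenation of
loops. If $\gamma_+$ and $\gamma_-$ are supported in $[0,1]$ and $[-1,0]$, then
\[
\Gamma\big(\pi_k^G(\gamma_+)\pi_k^G(\gamma_-)\big)
=\pi_k^G(\gamma_+)\boxtimes\pi_k^G(\gamma_-).
\]
For $G=SU(n)$, every sector is a direct sum of irreducible positive energy
representations of level $k$, and the finite direct sums form a modular
category \cite{wa,xu,klm}. Theorems \ref{thm:mqg}, \ref{thm:dual} and
\ref{thm:center} therefore give the following.

\begin{theorem}
For all $n\geq2$ and $k\geq1$, the modular category of $SU(n)$ at level $k$,
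completed under countable direct sums, is the Drinfeld center of the
corepresentation category of a measured quantum groupoid that is dual to
its own opposite, up to the choice of orientation for the braiding. \qed
\end{theorem}

Already the smallest case cannot be obtained from a finite quantum
groupoid. For $SU(2)$ at level $1$, the center has two simple objects, both of
dimension $1$, so its global dimension is $2$. The corepresentations of a
finite quantum groupoid form a unitary multifusion category. If the center
of such a category has a simple unit, it is the center of a unitary fusion
category $\mathcal{C}$. Its global dimension is then $(\dim\mathcal{C})^2$
\cite{egno}, which is either $1$ or at least $4$.

\begin{remark}
The results of Sections 3--5 also apply to nets with infinitely many
sectors. An example is the net of the $U(1)$-current, which is strongly
additive \cite{bsm} and has a sector for every real charge.
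\end{remark}

\end{document}
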